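\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pen}{Pen}

\begin{document}

\title[No grow-up for NLS with $\delta$]{Boundedness of global solutions to the slightly supercritical nonlinear Schr\"odinger equation with delta potential at all energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing nonlinear Schr\"odinger equation on the line, with a repulsive Dirac delta potential or with no potential, for powers $p>5$ close to $5$. We prove that every global solution is bounded in $H^1$, with no assumption on its size, symmetry or decay. The bound depends only on the mass, the energy and the distance to the ends of the lifespan. It follows that finite time blow-up is always stable.
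\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

The subject of this paper is the Cauchy problem
\begin{align}
\label{NLS}\tag{$\delta$NLS}
\begin{cases}
i\partial_t u+\partial_x^2u+\gamma\delta u+|u|^{p-1}u=0,\\
u(0)=u_0\in H^1(\R),
\end{cases}
\end{align}
with $\gamma\le0$ and $p>5$. Here $-\Delta_\gamma=-\partial_x^2-\gamma\delta$ is the self-adjoint operator given by the form $\|f'\|_{L^2}^2-\gamma|f(0)|^2$ on $H^1(\R)$. The value $\gamma=0$ is allowed, and our results are new in that case too.

Each $u_0$ generates a unique maximal solution $u\in C((T_-,T_+);H^1)$. It depends continuously on $u_0$, its $H^1$ norm tends to infinity at a finite endpoint, and it conserves
\[
M(u)=\|u\|_{L^2}^2,\qquad
E_\gamma(u)=\frac12\|\partial_xu\|_{L^2}^2-\frac\gamma2|u(t,0)|^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}
\]
(see \cite{GHW,FOO}). In positive time, $u$ \emph{blows up} if $T_+<\infty$. It \emph{grows up} if $T_+=\infty$ and $\limsup_{t\to\infty}\|\partial_xu(t)\|_{L^2}=\infty$. It \emph{scatters} if $T_+=\infty$ and $e^{-it\Delta_\gamma}u(t)$ converges in $H^1$.

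The global dynamics is understood at low energy. Put
\[
K_\gamma(f)=\|f'\|_{L^2}^2-\frac\gamma2|f(0)|^2-\frac{p-1}{2(p+1)}\|f\|_{L^{p+1}}^{p+1}.
\]
For $\omega>0$, let $n_{\omega,\gamma}$ be the infimum of $E_\gamma+\frac\omega2M$ over the nontrivial zeros of $K_\gamma$, and let $r_{\omega,\gamma}$ be the infimum over the even ones.

\begin{theorem}[Dynamics below the threshold (Ikeda--Inui \cite{II})]
\label{thm:II}
Let $\gamma<0$. Suppose that $(E_\gamma+\frac\omega2M)(u_0)$ is less than $n_{\omega,\gamma}$, or that $u_0$ is even and this quantity is less than $r_{\omega,\gamma}$. In each time direction, the solution scatters if $K_\gamma(u_0)>0$, and it blows up or grows up if $K_\gamma(u_0)<0$.
\end{theorem}

Gustafson and Inui \cite{GI1,GI2} classified the even solutions at the level $r_{\omega,\gamma}$, assuming finite variance when $K_\gamma<0$. At large energies even the first question of a classification has been open: can a solution grow up? We show that it cannot, if $p$ is close to $5$. Write $s_c=\frac12-\frac2{p-1}$ and $E_+=\max\{E_\gamma(u_0),0\}$.

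\begin{theorem}[Universal bound]
\label{thm:bound}
There is $p_*>5$ with the following property. For $5<p<p_*$ there is $C_p$ such that, for every $\gamma\le0$, every solution of \eqref{NLS} satisfies
\[
\tau^{1-s_c}\|\partial_xu(t)\|_{L^2}^2\le C_p\bigl(1+\tau^{-s_c}M(u_0)+\tau^{1-s_c}E_+\bigr)^{\frac{14}{p-5}}
\]
whenever $\tau>0$ and $[t-\tau,t+\tau]\subset(T_-,T_+)$.
\end{theorem}

\begin{theorem}[Global dynamics at all energies]
\label{thm:dyn}
Let $5<p<p_*$ and $\gamma\le0$.
\begin{enumerate}
\item No solution grows up: if $T_+=\infty$, then $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$.
\item The map $T_+:H^1(\R)\to(0,\infty]$ is continuous. In particular, the data that blow up in positive time form an open set.
\item Every datum on the boundary of the set of forward scattering data gives a forward global, bounded solution which does not scatter.
\item If $T_+<\infty$, then $\|\partial_xu(t)\|_{L^2}=O((T_+-t)^{-11/8})$ as $t\to T_+$.
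\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $5<p<p_*$, the words ``or grows up'' can be deleted from Theorem \ref{thm:II} and from every other result of that form for \eqref{NLS}.
\item Supercriticality is essential. For $p=5$ and $\gamma=0$, the rescaled ground states are global and have fixed mass, zero energy and arbitrarily large gradient. The minimal mass blow-up solution is a limit of global solutions. For the mass-critical equation in two dimensions, Martel and Rapha\"el \cite{MaR} constructed solutions which do grow up.
\item The number $p_*$ is an absolute constant produced by the proof. It is close to $5$ and we have not computed it. We prove nothing for $p\ge p_*$ or in higher dimensions.
\end{enumerate}
\end{remark}

\subsection{Background and idea of proof}

For the equation without potential, the alternative between blow-up and grow-up below the ground state was proved by Holmer and Roudenko \cite{HR}; see also \cite{AN,DWZ}. Very recently Yang \cite{Y} and Liu and Yang \cite{LY} excluded grow-up in that region, in dimensions $d\ge2$ with $0<s_c\le1/2$. Like Glassey's argument \cite{Gl}, these proofs need the virial functional to keep a fixed sign along the flow.

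There is no such sign at large energy. Even with finite variance, the virial identity then controls only time averages of $\|\partial_xu\|_{L^2}^2$, and this allows short spikes of increasing height. The known upper bounds for the blow-up rate are time averages as well (see \cite{MRS2}). For this reason, results on the asymptotics of large solutions, such as Tao's \cite{T}, take the $H^1$ bound as a hypothesis. Boundedness of global solutions is classical for nonlinear Klein--Gordon and heat equations \cite{Ca,Gi,Q}. To our knowledge it was not known for any focusing Schr\"odinger equation with a mass-supercritical pure power. In the slightly supercritical range, Merle, Rapha\"el and Szeftel \cite{MRS1} found one open set of blow-up solutions. Theorem \ref{thm:dyn} (2) applies to all blow-up solutions.

Our proof is a maximum principle in time and scale. Let $\sigma=(p-5)/2$ and let $\rho$ be the mass density. Suppose that a weight $\psi$ has $\psi''\ge-1$, with equality wherever the solution is concentrated. Then the second time derivative of $\int\psi\rho$ is at least a multiple of $\sigma\|u\|_{L^{p+1}}^{p+1}$, up to the energy and localization errors. We construct a supremum $\F(\rho)$ of affine functionals which measures concentration at unit scale. We then maximize $\lambda^{-\sigma}\F(\rho_\lambda(t))$, where $\rho_\lambda$ is the rescaled density.

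Maximality in $t$ bounds the second derivative from above. Maximality in $\lambda$ says that little mass is gained by passing to larger scales, and this makes the localization errors of order $\sigma^2$. The term of order $\sigma$ wins, so the maximum is controlled by the energy. The result is a subcritical bound on the local mass, which implies the $H^1$ bound.

The difficulty is that only the total energy is conserved. The solution may concentrate at many points, with unrelated masses and widths, and the weight must see all of them at once. We build it in three layers. The top layer is a maximum of parabolas, for which the effect of a change of scale can be computed exactly. The middle layer spreads its corners over points of moderate density. The bottom layer captures narrow concentrations of small mass.

Several ideas are borrowed. The logarithmic average of concave envelopes in the bottom layer, and Lemma \ref{lem:env}, are due to Yang and Liu--Yang \cite{Y,LY}. Absorbing the nonlinear term where the mass is small goes back to Ogawa and Tsutsumi \cite{OT}. Merle and Rapha\"el \cite{MeR} combined a scale invariant local mass with the localized virial identity. Maxima of quadratic functions appear as weights in Graf's work \cite{Gr} on $N$-body scattering. Rescaling at an extremal point is standard for parabolic equations \cite{Gi}.

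Section \ref{sec2} collects three preliminary lemmas. Section \ref{sec3} constructs $\F$, and Section \ref{sec4} proves the virial estimate at an extremal scale. The theorems are proved in Section \ref{sec5}. Appendix \ref{appA} contains the proof of Lemma \ref{lem:env}.

\subsection{Notations}

We use the exponents
\[
q=\frac{p-1}2,\qquad \sigma=q-2,\qquad \beta=\frac\sigma q=1-\frac2q=2s_c,\qquad k=1+\frac2q=2-\beta .
\]
A \emph{density} is a nonnegative function $\rho\in L^1(\R)$. We write $\rho(I)=\int_I\rho$, $B(x,r)=(x-r,x+r)$ and
\[
\rho_{y,L}(x)=L^{2/q}\rho(y+Lx),\qquad \rho_\lambda=\rho_{0,\lambda}.
\]
A \emph{potential} of $\rho$ is a $C^1$ function $\Phi$ with $\Phi''=\rho$. The space $H^m_c$ consists of the real $H^m$ functions with compact support.

Four parameters are chosen in the following order: a small $\eta$, then a small $\eps\le1/100$, then a large $n_0\ge1$, and finally a small $\sigma\le1/10$. We set
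\[
N=\frac{n_0}\sigma,\qquad \kappa_*=\frac{e^{-n_0}}{300},\qquad \kappa=10^{-4}\kappa_*,
\]
and take $\sigma$ so small that $N\ge1/\eps$, $N^\sigma\le2$ and $\eps^{-\beta}\le2$. The letters $c,C$ and the symbol $\lesssim$ refer to absolute constants. The symbol $\lesssim_*$ allows dependence on $\eta,\eps,n_0$, but not on $\sigma$.

\section{Preliminaries}
\label{sec2}

\subsection{Localized virial identity}

The construction uses only the following structure.

\begin{definition}
A \emph{state} is a triple $(\rho,b,G)$ of real functions such that $\rho=f^2$ with $0\le f\in H^1$, $G\in L^1$, and
\[
f'^2+\rho^{q+1}\le G,\qquad 4f'^2-16\rho^{q+1}\le b\le 4G.
\]
For bounded $h$ with $h'\in L^2$ we put $\T[h]=\int(hb+h'\rho')\,dx$.
\end{definition}

Note that $|b|\le16G$. A state remains a state if $\rho$ is replaced by $\rho_{y,L}$, and $b,G$ by $L^{2+2/q}b(y+L\cdot)$, $L^{2+2/q}G(y+L\cdot)$.

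Let $g^e(x)=\frac12(g(x)+g(-x))$. The \emph{state of} $u\in H^1$ is
\[
\rho=(|u|^2)^e,\quad b=\Bigl(4|u'|^2-\frac{2q}{q+1}|u|^{p+1}\Bigr)^e,\quad G=(|u'|^2+|u|^{p+1})^e.
\]
This is a state, because $f'^2\le(|u'|^2)^e$ and $\rho^{q+1}\le(|u|^{p+1})^e\le8\rho^{q+1}$. Taking even parts removes the force exerted by the potential. The function $u$ itself need not be even.

\begin{lemma}
\label{lem:virial}
Let $u$ solve \eqref{NLS}, and let $(\rho,b,G)$ be the state of $u(t)$. If $\psi\in H^3_c$ and $\psi''\ge-2$, then $J(t)=\int\psi\rho\,dx$ is of class $C^2$ and
\[
J''\ge\T[1+\psi'']+\frac\sigma4\int G\,dx-9E_+ .
\]
\end{lemma}

\begin{proof}
We have $J=\int\psi^e|u|^2$ and $(\psi^e)'(0)=0$. For smooth $\psi$, the localized virial identity \cite{BV,II} therefore reads
\[
J''=\T[\psi'']-2\gamma\psi''(0)|u(t,0)|^2 .
\]
It extends to $\psi\in H^3_c$ by density, and the right side is continuous in $t$. Also
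\[
\T[1]=8E_\gamma+4\gamma|u(t,0)|^2-\frac{2\sigma}{q+1}\|u\|_{L^{p+1}}^{p+1}.
\]
Since $-\gamma(2+\psi''(0))\ge0$, we get $J''\ge\T[1+\psi'']+\frac\sigma2\|u\|_{L^{p+1}}^{p+1}-8E_+$. Finally $\int G\le2E_++2\|u\|_{L^{p+1}}^{p+1}$.
\end{proof}

\subsection{A Gagliardo--Nirenberg type inequality}

Let $\Lambda=\{2^{jq/2}:j\in\mathbb Z\}$. For a closed set $\Sigma$ and $\lambda>0$, put
\[
Z_\lambda(\Sigma)=\{x\in\Sigma:\rho(\Sigma\cap B(x,\lambda))\ge\lambda^\beta/64\}.
\]

\begin{lemma}
\label{lem:GN}
Let $\rho=f^2$ with $0\le f\in H^1$. Let $\zeta\in H^1_{\rm loc}$ satisfy $0\le\zeta\le1$ and vanish outside $\Sigma$. Put $\xi=\zeta\rho$ and $v=2\zeta f'+\zeta'f$. Then, for $0<\Theta\le\infty$,
\[
\int_{\{\xi\le\Theta\}}\xi^q\rho\,dx\le\frac1{64}\int v^2dx+64\sum_{\lambda\in\Lambda,\ \lambda>\Theta^{-q/2}}\lambda^{-2}\rho(Z_\lambda(\Sigma)).
\]
\end{lemma}

\begin{proof}
Let $\theta=2^j<\Theta$ and $\lambda=\theta^{-q/2}$, so that $\lambda^\beta=\theta^{-\sigma/2}=\theta\lambda$. Let $I$ be a component of $\{\xi>\theta\}$ on which $\xi$ exceeds $2\theta$ somewhere.

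Suppose that $\rho(I)\le\lambda^\beta/64$. Since $\xi'=fv$, the Cauchy--Schwarz inequality gives $\theta^2\le\rho(I)\int_{I\cap\{\xi<2\theta\}}v^2$. Hence
\[
(4\theta)^q\rho(I)\le64\,\theta^\sigma\rho(I)^2\int_{I\cap\{\xi<2\theta\}}v^2\le\frac1{64}\int_{I\cap\{\xi<2\theta\}}v^2 .
\]
If instead $\rho(I)>\lambda^\beta/64$, then $I\subset Z_\lambda(\Sigma)$. Indeed, for $x\in I$, either $B(x,\lambda)$ contains $I$, or it meets $I$ in an interval of length at least $\lambda$ on which $\rho>\theta$. Therefore
\[
\int_{\{2\theta<\xi\le4\theta\}}\xi^q\rho\le\frac1{64}\int_{\{\theta<\xi<2\theta\}}v^2+64\lambda^{-2}\rho(Z_\lambda(\Sigma)).
\]
Now sum over $j$.
\end{proof}

\subsection{Concave envelopes}

For a bounded open set $\Omega$, let $\phi_\Omega$ vanish outside $\Omega$ and equal $\frac12(x-a_1)(a_2-x)$ on each component $(a_1,a_2)$. For $g=F^2$ with $0\le F\in H^1$, define
\[
g_*(x)=\sup_{y\ne x}\frac2{(y-x)^2}\int_x^y(y-z)g(z)\,dz,\qquad \Omega_\theta=\{g_*>\theta\}.
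\]
The next lemma is essentially contained in \cite[Section 2]{LY}. A proof is given in Appendix \ref{appA}.

\begin{lemma}
\label{lem:env}
The following hold.
\begin{enumerate}
\item The function $g_*\ge g$ is continuous, tends to zero at infinity, and satisfies $\|(\sqrt{g_*})'\|_{L^2}\lesssim\|F'\|_{L^2}$.
\item For $\theta>0$, the mean of $g$ over each component of $\Omega_\theta$ is $\theta$. The set $\Omega_\theta$ maximizes $\int\phi_\Omega(g-\theta)$ among bounded open sets $\Omega$.
\item If $\mu\in C_c^\infty(0,\infty)$ and $\phi=\int\mu(\theta)\phi_{\Omega_\theta}d\theta$, then
\[
\phi''=\mu(g_*)(g_*-g)-\int_0^{g_*}\mu(\theta)\,d\theta .
\]
\end{enumerate}
\end{lemma}

\section{Construction of the virial weights}
\label{sec3}

We regard functionals of $\rho$ also as functionals of its potential. A compactly supported function $\pi$ \emph{supports} a functional $\mathcal A$ at $\Phi$ if
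\[
\mathcal A[\widetilde\Phi]-\mathcal A[\Phi]\ge\int\pi(\widetilde\Phi-\Phi)\,dx
\]
for all potentials $\widetilde\Phi$ of all densities. The supporting functions below are given by explicit formulas. They depend measurably on their parameters and are bounded in $H^1$ on compact parameter sets. Their integrals over the parameters thus belong to $H^1$.

\subsection{Concentrations of small mass}

Fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta=0$ on $[1,\infty)$. Put
\[
W(\theta)=\vartheta\bigl(N^{-1}\log(\theta/N)\bigr)^2,\qquad \mu=-W'.
\]
Then $\mu$ is a probability density on $[N,Ne^N]$, and $\theta\mu+\theta^2|\mu'|\lesssim1/N$. For a density $g$, define
\[
S(g)=\int\mu(\theta)\sup_\Omega\int\phi_\Omega(g-\theta)\,dx\,d\theta,
\]
where $\Omega$ ranges over bounded open sets whose components have length at most $\eps$. Since $0\le\phi_\Omega\le\eps^2$,
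\begin{equation}
\label{eq:S}
|S(g)-S(\widetilde g)|\le\eps^2\|g-\widetilde g\|_{L^1},\qquad 0\le S(g)\le\int(g-N)_+\le N^{-q}\int g^{q+1}.
\end{equation}

\begin{lemma}
\label{lem:bottom}
Let $0\le\chi\le1$ be smooth, with $\chi'$ compactly supported and $|\chi'|+|\chi''|+|\chi'''|\lesssim1$. Put $\Sigma=\supp\chi$. Let $(\rho,b,G)$ be a state such that $\rho(\Sigma\cap I)\le\kappa_*$ for every unit interval $I$. Then there is $h\ge-C/N$, vanishing outside $\Sigma$, such that $h-\chi^2\in H^1_c$ supports $S(\chi^2\rho)$ and
\[
\T[h]\ge-C\int\chi'^2\rho-\frac CN\int_\Sigma G-C\sum_{\lambda\in\Lambda,\ \lambda\ge1}\lambda^{-2}\rho(Z_\lambda(\Sigma)).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1. The weight.} Put $H=\chi^2$, $F=\chi f$ and $g=F^2$. We may assume $F\not\equiv0$. By Lemma \ref{lem:env} (1),
\begin{equation}
\label{eq:fisher}
\int\frac{g'^2+g_*'^2}{g_*}\lesssim\int F'^2\lesssim\int_\Sigma G+\int\chi'^2\rho .
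\end{equation}
If $\theta\ge N$, a component $I$ of $\Omega_\theta$ satisfies $N|I|\le\kappa_*(|I|+1)$, so $|I|\le1/N\le\eps$. Thus $\Omega_\theta$ attains the supremum in $S(g)$. With $\phi=\int\mu\,\phi_{\Omega_\theta}d\theta$, it follows that
\[
S(H\widetilde\rho)-S(H\rho)\ge\int H\phi\,(\widetilde\rho-\rho)
\]
for every density $\widetilde\rho$. We take $h=H+(H\phi)''$. Lemma \ref{lem:env} (3) gives $h=\zeta^2+h_1$, where
\[
\zeta=\chi\sqrt{W(g_*)},\qquad h_1=H\mu(g_*)(g_*-g)+2H'\phi'+H''\phi .
\]

\textbf{Step 2. The term $h_1$.} We have $|\phi|+|\phi'|\lesssim1/N$ and $|\phi''|\lesssim1$, and these functions vanish outside $\Omega_N$. Hence
\[
|h_1|\lesssim\frac1N1_\Sigma,\qquad |h_1'|\lesssim\frac HN\,\frac{|g'|+|g_*'|}{g_*}+1_{\Sigma\cap\Omega_N}.
\]
In particular $h\ge-C/N$. Jensen's inequality on the components of $\Omega_N$ gives $N^{q+1}|\Omega_N|\le\int g^{q+1}\le\int_\Sigma\rho^{q+1}$. By H\"older's inequality, $\rho(\Sigma\cap\Omega_N)\le N^{-q}\int_\Sigma G$. Moreover $H|\rho'|\le2\sqrt{g_*}|f'|1_\Sigma$. The Cauchy--Schwarz inequality and \eqref{eq:fisher} now yield
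\[
|\T[h_1]|\lesssim\frac1N\int_\Sigma G+\int\chi'^2\rho .
\]

\textbf{Step 3. The term $\zeta^2$.} Let $\xi$ and $v$ be as in Lemma \ref{lem:GN}. Completing the square,
\[
\T[\zeta^2]\ge\int v^2-\int\zeta'^2\rho-16\int\zeta^2\rho^{q+1}.
\]
Here $\zeta'^2\rho\lesssim\chi'^2\rho+N^{-2}g_*'^2/g_*$, which is handled by \eqref{eq:fisher}.

Where $\zeta^2\ge1/N$ we have $g\le Ne^N$ and $H\ge1/N$. There $\xi\le\rho\le\Theta:=N^2e^N$, and $\zeta^2\rho^{q+1}=\zeta^{-\sigma}\xi^q\rho\le2\xi^q\rho$. Thus
\[
16\int\zeta^2\rho^{q+1}\le\frac{16}N\int_\Sigma G+32\int_{\{\xi\le\Theta\}}\xi^q\rho .
\]
Apply Lemma \ref{lem:GN} and absorb the resulting term $\frac12\int v^2$. If $\Theta^{-q/2}<\lambda<1$, then
\[
\frac{\lambda^\beta}{64}>\frac{N^{-\sigma}e^{-n_0/2}}{64}>2\kappa_*,
\]
so $Z_\lambda(\Sigma)$ is empty. Only the scales $\lambda\ge1$ remain.
\end{proof}

Fix an even $\chi_0\in C_c^\infty(-1,1)$ with $0\le\chi_0\le1$ and $\int\chi_0^2=1$. For $L>0$, define
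\[
\Phi_L(y)=\int\chi_0(x)^2\Phi(y+Lx)\,dx+L^{1+\beta}S(\chi_0^2\rho_{y,L}).
\]
The mass of $\rho_{y,L}$ in $B(0,1)$ is $L^{-\beta}\rho(B(y,L))$. So convexity of $\Phi$ and \eqref{eq:S} give
\begin{equation}
\label{eq:sandwich}
\Phi(y)\le\Phi_L(y)\le\Phi(y)+L\rho(B(y,L)).
\end{equation}

Suppose that $\rho(B(y,L))\le\kappa_*L^\beta$. Apply Lemma \ref{lem:bottom} to the rescaled state, with $\chi=\chi_0$. The sets $Z_\lambda(\Sigma)$ with $\lambda\ge1$ are empty. Putting $\pi_y(y+Lx)=L^{-1}h(x)$, we find that $\Phi_L(y)$ is supported by a function $\pi_y\in H^1_c$ such that
\begin{equation}
\label{eq:pi}
\begin{gathered}
\pi_y=0\text{ outside }B(y,L),\qquad \pi_y\ge-\frac C{NL},\\
\T[\pi_y]\ge-\frac C{L^3}\rho(B(y,L))-\frac C{NL}\int_{B(y,L)}G .
\end{gathered}
\end{equation}

\subsection{Concentrations of large mass}

For $R\ge1$, put
\[
r=\eps R,\qquad L=\eps/R,\qquad \theta=128\,\kappa R^{2/q}/\eps .
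\]
Then $L\le r$, $\theta r=128\kappa R^k$ and $\theta L\le256\kappa L^\beta$. Define
\[
P_R(x)=\frac1r\int_0^r\max_{|z|\le10r}\Bigl[\frac{\Phi_L(x+z)+\Phi_L(x-z)}2-\frac\theta2(z-a)^2\Bigr]da-\Phi(x).
\]
This depends only on $\rho$, and it is continuous in $(R,x)$. By \eqref{eq:sandwich} and convexity,
\begin{equation}
\label{eq:P}
0\le P_R(x)\le6r\rho(B(x,11r)).
\end{equation}
By \eqref{eq:S}, it is a Lipschitz function of $\rho\in L^1(B(x,11r))$ with constant $6r$.

\begin{lemma}
\label{lem:middle}
Let $(\rho,b,G)$ be a state with $\rho(B(x,R))\le128\kappa R^k$. Then $P_R(x)+\Phi(x)$ is supported by a function $\Pi_x\in H^1_c$, vanishing outside $B(x,4r)$, such that $\Pi_x\ge-C/(Nr)$ and
\[
\T[\Pi_x]\ge-\frac C{rL^2}\rho(B(x,4r))-\frac C{Nr}\int_{B(x,4r)}G .
\]
\end{lemma}

\begin{proof}
Put $\Psi(z)=\frac12(\Phi(x+z)+\Phi(x-z))$, and define $\widetilde\Psi$ in the same way from $\Phi_L$. Let $m(z,\ell)=\int_{B(z,\ell)}\Psi''$. For $|z|\le10r$, we have
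\[
\Psi(z)\le\widetilde\Psi(z)\le\Psi(z)+Lm(z,L),\qquad m(z,L)\le\theta r,\qquad|\Psi'(z)|\le\theta r/2 .
\]

Let $z=z(a)$ be the smallest maximizer in the definition of $P_R(x)$. Comparison with the point $a$ gives $\frac\theta2(z-a)^2\le\frac{\theta r}2|z-a|+\theta r^2$. Hence $|z-a|\le2r$ and $|z|\le3r$. We may therefore also compare with $z\pm5L$, which gives
\begin{equation}
\label{eq:compare}
\Psi(z\pm5L)-\Psi(z)\mp5L\theta(z-a)\le Lm(z,L)+\tfrac{25}2\theta L^2 .
\end{equation}
The mean of the two left sides is
\[
\frac12\int(5L-|y-z|)_+\Psi''(y)\,dy\ge Lm(z,L)+Lm(z,2L).
\]
Thus $m(z,2L)\le13\theta L$. In particular $\rho(B(x\pm z,L))\le26\theta L\le\kappa_*L^\beta$, and \eqref{eq:pi} is available at the points $x\pm z$. The function
\[
\Pi_x=\frac1{2r}\int_0^r(\pi_{x+z(a)}+\pi_{x-z(a)})\,da
\]
then supports $P_R(x)+\Phi(x)$.

It remains to bound the overlap in this integral. By \eqref{eq:compare} and convexity of $\Psi$,
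\[
|a-z(a)+\Psi'(z(a))/\theta|\le6L .
\]
If $|z(a)-z(a')|\le2L$, then $|\Psi'(z(a))-\Psi'(z(a'))|\le13\theta L$, and so $|a-a'|\le27L$. Hence, for each $y$ and each sign, the set of $a$ with $y\in B(x\pm z(a),L)$ has measure at most $27L$. Integrating \eqref{eq:pi} in $a$ gives the stated bounds.
\end{proof}

\subsection{The concentration functional}

A \emph{family} is a finite collection $\C=\{(y_i,R_i)\}$ with $y_i\in\R$ and $R_i\ge1$. Fix a smooth probability density $\chi_1$ supported in $[-1,1]$. To $\C$ we associate
\begin{gather*}
\varphi_i(x)=\tfrac12\bigl(R_i^2-(x-y_i)^2\bigr)_+,\qquad\varphi=\max_i\varphi_i,\qquad\Pen=\kappa\sum_iR_i^{k+2},\\
d(x)=\min_i(|x-y_i|-2R_i),\qquad R(x)=\max\{1,-d(x)\},\\
\chi=\chi_1*\min\{1,(d-1)_+\},\qquad\Sigma=\supp\chi,\qquad\nu=\varphi''+(1-\chi^2)\,dx .
\end{gather*}
The empty family is allowed, with $\varphi=0$ and $R=\chi=1$.

The function $R$ is $1$-Lipschitz, $\varphi\le R^2/2$ and $|\varphi'|\le R$. We have $\chi=0$ on $\{d\le0\}$ and $\chi=1$ on $\{d\ge3\}$. Thus $\varphi=0$ and $R=1$ on $\Sigma$. The measure $\nu$ is nonnegative and is carried by $\{d\le3\}$. It consists of a part with bounded density on $\{\varphi=0\}$ and of atoms at the corners of $\varphi$. The bound on $\varphi'$ gives $\nu(B(y,R(y)/2))\le4R(y)$ for all $y$. So Fubini's theorem shows that, for $g\ge0$, $l=\pm1$ and a Borel set $O$,
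\begin{equation}
\label{eq:fubini}
\int_OR(x)^l\int_{B(x,11\eps R(x))}g\,dy\,d\nu(x)\lesssim\int_{O'}R^{l+1}g\,dy ,
\end{equation}
where $O'$ is the union of the intervals $B(x,11\eps R(x))$ over $x\in O\cap\supp\nu$. We write $\B$ for the union of $\supp\chi'$ and the set $O'$ corresponding to $O=\R$.

\begin{definition}
For a density $\rho$, we set
\[
V(\C,\rho)=\int\varphi\rho\,dx-\Pen+\int P_{R(x)}(x)\,d\nu(x)+S(\chi^2\rho)
\]
and $\F(\rho)=\sup_\C V(\C,\rho)$.
\end{definition}

We call the last two terms of $V$ the \emph{corrections}. By \eqref{eq:P} and \eqref{eq:fubini},
\begin{equation}
\label{eq:V}
0\le V(\C,\rho)-\Bigl(\int\varphi\rho-\Pen\Bigr)\le C\eps\int_\B R^2\rho+S(\chi^2\rho).
\end{equation}

\begin{lemma}
\label{lem:F}
The following hold.
\begin{enumerate}
\item Suppose that a pair $(y,\ell)$ is added to $\C$ or removed from it, and that $R(y)\le10\ell$ for $\C$. Then the corrections decrease by at most $C\eps\ell^2\rho(B(y,10\ell))$.
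\item The supremum defining $\F(\rho)$ is attained, $\F$ is continuous in the $L^1$ norm, and $0\le\F(\rho)\lesssim_*\|\rho\|_{L^1}+\|\rho\|_{L^1}^3$.
\item If $\|\rho\|_{L^\infty}\le c\kappa$, then $\F(\rho)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). The functions $\varphi$, $R$ and $\chi$ are unchanged outside $B(y,5\ell)$, and $R\le15\ell$ on that interval for $\C$. The new $P$-term is nonnegative there. So the loss is at most the old $P$-term over the closed interval, plus $\eps^2\rho(B(y,5\ell))$. Now use \eqref{eq:P} and \eqref{eq:fubini}.

(2). The empty family shows that $\F\ge0$. For a nonempty family,
\[
V(\C,\rho)\le C\|\rho\|_{L^1}\max_iR_i^2-\kappa\sum_iR_i^{k+2}.
\]
This gives the upper bound. It also bounds the radii and the number of pairs in any family with $V\ge0$, locally uniformly in $\rho$. For such families $V(\C,\cdot)$ is uniformly Lipschitz on $L^1$, so $\F$ is continuous.

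Along a maximizing sequence, pairs whose centers tend to infinity can be discarded. Indeed, this lowers $\Pen$ and changes the other terms by $o(1)$. The remaining parameters converge along a subsequence. Then $\varphi$, $R$ and $\chi$ converge uniformly and $\nu$ converges weakly, so the limit family is a maximizer.

(3). Here $S(\chi^2\rho)=0$. Also $\int\varphi+\int_\B R^2\lesssim\sum R_i^3$ and $k+2\ge3$. Thus \eqref{eq:V} gives $V\le0$.
\end{proof}

\section{The virial estimate at an extremal scale}
\label{sec4}

Throughout this section $(\rho,b,G)$ is a state, and $\C$ is a family with $V(\C,\rho)=\F(\rho)$.

\subsection{Properties of a maximizing family}

\begin{lemma}
\label{lem:mass}
We have $\rho(B(x,\ell))\le128\kappa\ell^k$ whenever $\ell\ge R(x)$.
\end{lemma}

\begin{proof}
Let $m<\infty$ be the supremum of $\ell^{-k}\rho(B(x,\ell))$ over all $x$ and all $\ell\ge R(x)$. Choose such $x$ and $\ell$ with $\rho(B(x,\ell))\ge m\ell^k/2$, and add the pair $(x,4\ell)$ to $\C$.

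On $B(x,\ell)$ we have $\varphi\le2\ell^2$, while the new parabola is at least $15\ell^2/2$. So $\int\varphi\rho$ increases by at least $\frac52m\ell^{k+2}$. The penalty increases by at most $256\kappa\ell^{k+2}$. By Lemma \ref{lem:F} (1), the corrections lose at most $C\eps m\ell^{k+2}$. Since $\C$ is maximizing, $(\frac52-C\eps)m\le256\kappa$. The claim follows if $\eps$ is small.
\end{proof}

For $\lambda\ge1$, put
\[
\varphi^\lambda(x)=\max_i\tfrac12\bigl(R_i^2-\lambda^{-2}(x-y_i)^2\bigr)_+,\qquad D=\varphi^{10}-\varphi\ge0 .
\]
Observe that
\begin{equation}
\label{eq:D}
D(x)\ge\tfrac14(x-y_i)^2\quad\text{if }\varphi(x)=\varphi_i(x)>0 .
\end{equation}

\begin{lemma}
\label{lem:D}
If $\eta$ is small and $\eps$ is a sufficiently small multiple of $\eta^2$, then $D\ge c\eta^2R^2$ on $\B$.
\end{lemma}

\begin{proof}
Let $x\in\supp\nu\cup\supp\chi'$. Since $d(x)\le3$, some pair satisfies $|x-y_l|\le5R_l$. Let $R_*$ be the largest radius among these pairs. Then $R(x)\le2R_*$. We claim that one of these pairs satisfies
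\begin{equation}
\label{eq:claim}
\tfrac12\bigl(R_l^2-\tfrac1{100}(x-y_l)^2\bigr)-\varphi(x)\ge\tfrac14\eta^2R_*^2 .
\end{equation}

If $\varphi(x)\le R_*^2/4$, take the pair with radius $R_*$, for which the first term is at least $3R_*^2/8$. Otherwise $x$ is a corner of $\varphi$. Then $\varphi(x)=\varphi_i(x)=\varphi_j(x)$ for two indices $i\ne j$, and $R_i,R_j\in[R_*/2,R_*]$. If $|x-y_i|\ge\eta R_*$ or $|x-y_j|\ge\eta R_*$, then \eqref{eq:claim} holds for that index.

In the remaining case $|y_i-y_j|\le2\eta R_*$ and $|R_i^2-R_j^2|\le\eta^2R_*^2$. Hence $|\varphi_i-\varphi_j|\lesssim\eta R_*^2$ everywhere. Remove the pair $j$, noting that $R(y_j)\le6R_j$. By Lemma \ref{lem:F} (1) and Lemma \ref{lem:mass}, the integral $\int\varphi\rho$ and the corrections together lose at most $C(\eta+\eps)\kappa R_j^{k+2}$. The penalty drops by $\kappa R_j^{k+2}$. For small $\eta$ this contradicts maximality, and \eqref{eq:claim} follows.

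On $B(x,11\eps R(x))$, the left side of \eqref{eq:claim} has Lipschitz constant at most $CR_*$, and $R\le3R_*$. Thus $D\ge(\eta^2/4-C\eps)R_*^2\ge c\eta^2R^2$ there.
\end{proof}

\subsection{Concentration at an extremal scale}

We call $\rho$ \emph{extremal} if
\begin{equation}
\label{eq:ext}
\F(\rho_\lambda)\le\lambda^\sigma\F(\rho)\quad\text{for all }\lambda\ge1 .
\end{equation}
The next lemma is where the smallness of $p-5$ is decisive.

\begin{lemma}
\label{lem:flat}
If $\rho$ is extremal, then
\[
\int_\B R^2\rho+\sum_{\lambda\in\Lambda,\ \lambda\ge1}\lambda^{-2}\rho(Z_\lambda(\Sigma))\lesssim_*\sigma^2\int G,\qquad\F(\rho)\lesssim_*\sigma\int G .
\]
\end{lemma}

\begin{proof}
Put
\[
A=\int\varphi\rho,\quad X=\int D\rho,\quad Y=\int_\B R^2\rho,\quad S_0=S(\chi^2\rho),\quad U=\int G .
\]
By \eqref{eq:S}, $S_0\le\sigma^2U$. By Lemma \ref{lem:D}, $Y\lesssim\eta^{-2}X$. By \eqref{eq:V},
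\begin{equation}
\label{eq:Fup}
0\le\F(\rho)\le A-\Pen+C\eps Y+S_0 .
\end{equation}

\textbf{Claim 1.} $X+Y\lesssim_*\sigma A+S_0$.

Test $\F(\rho_\lambda)$ with the family $\{(y_i/\lambda,R_i)\}$. The lower bound in \eqref{eq:V} gives
\[
\F(\rho_\lambda)\ge\lambda^{-\beta}\int\varphi^\lambda\rho-\Pen .
\]
Take $\lambda=10$ and use \eqref{eq:ext} and \eqref{eq:Fup}. The penalty terms combine with a favorable sign, and we obtain
\[
X\le(10^{\sigma+\beta}-1)A+C\eps Y+CS_0 .
\]
We fix $\eps$ so small relative to $\eta^2$ that $C\eps Y\le X/2$. Since $\beta\le\sigma$, the claim follows.

\textbf{Claim 2.} $\rho(Z_\lambda(\Sigma))\lesssim_*\lambda(\sigma A+S_0)$ for $\lambda\ge1$.

Let $\{x_l\}$ be a maximal $2\lambda$-separated subset of $Z_\lambda(\Sigma)$, and put $Z=\Sigma\cap\bigcup_lB(x_l,2\lambda)$. Then $Z\supset Z_\lambda(\Sigma)$. The intervals $B(x_l,\lambda)$ are disjoint, so there are at most $64\lambda^{-\beta}\rho(Z)$ of them.

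Add the pairs $(x_l/\lambda,3)$ to the family used in Claim 1. In the original variable, the resulting weight is at least $\varphi$ everywhere. It is at least $5/2$ on $Z$, where $\varphi=0$. The added penalty is at most $81\cdot64\,\kappa\lambda^{-\beta}\rho(Z)\le\lambda^{-\beta}\rho(Z)$. Hence
\[
\F(\rho_\lambda)\ge\lambda^{-\beta}(A+\rho(Z))-\Pen .
\]
With \eqref{eq:ext} and \eqref{eq:Fup}, this gives
\[
\rho(Z)\le(\lambda^{\sigma+\beta}-1)A+\lambda^{\sigma+\beta}(C\eps Y+S_0).
\]
Since $\lambda^{\sigma+\beta}-1\le2\sigma\lambda$, Claim 2 follows from Claim 1.

\textbf{Claim 3.} $A\lesssim_*\sigma U$.

If $\sigma A\le S_0$, this follows from $S_0\le\sigma^2U$. Otherwise Claim 1 and \eqref{eq:Fup} give $X\le C_1\sigma A$ and $\Pen\le C_1A$, where $C_1$ does not depend on $\sigma$. Put $a=2\sqrt{C_1\sigma}$ and
\[
O=\bigcup_i\{x:\varphi(x)=\varphi_i(x),\ |x-y_i|<aR_i\}.
\]
Outside $O$ we have $\varphi\le2D/a^2$ by \eqref{eq:D}. So the complement of $O$ contributes at most $A/2$ to $A$. Moreover,
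\[
\int_O\varphi^{1+1/q}\le2a\sum_iR_i^{3+2/q}=\frac{2a}\kappa\Pen\le\frac{2aC_1}\kappa A .
\]
By H\"older's inequality, $A/2\le U^{1/(q+1)}(2aC_1A/\kappa)^{q/(q+1)}$. Thus $A\lesssim_*a^qU\lesssim_*\sigma U$.

Claim 3 gives $\sigma A+S_0\lesssim_*\sigma^2U$. The first estimate now follows from Claims 1 and 2, and the second from \eqref{eq:Fup}.
\end{proof}

\subsection{The virial estimate}

\begin{proposition}
\label{prop:main}
If $n_0$ is large and $\sigma$ is sufficiently small, the following holds. For every state with extremal $\rho$, there is $\psi\in H^3_c$ with $\psi''\ge-2$ such that
\begin{equation}
\label{eq:sub}
\F(\widetilde\rho)-\F(\rho)\ge\int\psi(\widetilde\rho-\rho)\,dx
\end{equation}
for all densities $\widetilde\rho$, and
\[
\T[1+\psi'']\ge-\frac\sigma8\int G\,dx .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:mass}, Lemma \ref{lem:middle} applies at every $x$ with $R=R(x)$. Let $\Pi_x$ be the resulting function. Since $R=1$ on $\Sigma$ and $128\kappa\le\kappa_*$, Lemma \ref{lem:bottom} applies to $\chi$. Let $h_0$ be the resulting function, and put
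\[
h=h_0+\int\Pi_x\,d\nu(x).
\]

Because $\int\varphi\rho=\int\Phi\,d\varphi''$ and $\varphi''-\nu=(\chi^2-1)\,dx$, we have
\[
V(\C,\rho)=\int(\chi^2-1)\Phi\,dx+\int\bigl(P_{R(x)}(x)+\Phi(x)\bigr)d\nu(x)+S(\chi^2\rho)-\Pen .
\]
So $h-1\in H^1_c$ supports $V(\C,\cdot)$ at $\Phi$. As $\C$ is maximizing, it also supports $\F$. Adding affine functions to $\Phi$ does not change $\F$, and therefore $h-1$ is orthogonal to them. Hence $h-1=\psi''$ for some $\psi\in H^3_c$, and \eqref{eq:sub} holds.

In Lemma \ref{lem:middle}, $1/r=1/(\eps R)$ and $1/(rL^2)=R/\eps^3$. Integrate its bounds against $\nu$ by means of \eqref{eq:fubini}, and add the bounds of Lemma \ref{lem:bottom}. Since $\supp\chi'\subset\B$, we get $h\ge-C/(\eps N)$ and
\[
\T[h]\ge-\frac C{\eps N}\int G-\frac C{\eps^3}\int_\B R^2\rho-C\sum_{\lambda\in\Lambda,\ \lambda\ge1}\lambda^{-2}\rho(Z_\lambda(\Sigma)).
\]
Here $C$ is absolute and $N=n_0/\sigma$. Fix $n_0$ so that $C/(\eps n_0)\le1/16$. Then $h\ge-1$, and the first term is at least $-\frac\sigma{16}\int G$. By Lemma \ref{lem:flat}, the other two terms have size $\lesssim_*\sigma^2\int G$. They are at least $-\frac\sigma{16}\int G$ once $\sigma$ is small.
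\end{proof}

The parameters $\eta,\eps,n_0$ are now fixed absolute constants. All conditions imposed on $\sigma$ hold for $0<\sigma<\sigma_*$, where $\sigma_*$ is an absolute constant. We set $p_*=5+2\sigma_*$.

\section{Proofs of the main theorems}
\label{sec5}

If $u$ solves \eqref{NLS}, then $\lambda^{1/q}u(t_0+\lambda^2t,\lambda x)$ solves it with $\gamma$ replaced by $\lambda\gamma$. Its mass is $\lambda^{-\beta}M$ and its energy is $\lambda^{2-\beta}E_\gamma$.

\subsection{Proof of Theorem \ref{thm:bound}}

By scaling and time translation, we may assume $t=0$ and $\tau=1$. Let $\rho(t)$ be the density in the state of $u(t)$, and write $M=M(u_0)$.

\textbf{Step 1. Choice of a time and a scale.} On $[-1,1]\times(0,\infty)$, consider
\[
\Gamma(t,\lambda)=(1-t^2)\lambda^{-\sigma}\F(\rho_\lambda(t)).
\]
By Lemma \ref{lem:F}, $\Gamma$ is continuous and tends to zero uniformly as $\lambda\to\infty$. It vanishes for small $\lambda$, because $u$ is bounded on $[-1,1]\times\R$. We claim that
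\begin{equation}
\label{eq:Gamma}
\sup\Gamma\lesssim_*(1+M)^3+E_+ .
\end{equation}
We may assume that the supremum is positive. It is then attained at a point $(t_0,\lambda_0)$ with $w:=1-t_0^2>0$. Put $\F_0=\F(\rho_{\lambda_0}(t_0))$. By Lemma \ref{lem:F} (2),
\begin{equation}
\label{eq:F0}
\F_0\lesssim_*(1+M)^3\max\{1,\lambda_0^{-3\beta}\}.
\end{equation}
This proves \eqref{eq:Gamma} if $\lambda_0\ge1$, so assume $\lambda_0<1$.

\textbf{Step 2. The maximum principle.} Let $\widetilde u(t,x)=\lambda_0^{1/q}u(t_0+\lambda_0^2t,\lambda_0x)$, and let $(\widetilde\rho,\widetilde b,\widetilde G)$ be its state. Maximality in $\lambda$ shows that $\widetilde\rho(0)$ is extremal. Take $\psi$ from Proposition \ref{prop:main} and put $J(t)=\int\psi\widetilde\rho(t)$. By Lemma \ref{lem:virial}, Proposition \ref{prop:main} and Lemma \ref{lem:flat},
\[
J''(0)\ge\frac\sigma8\int\widetilde G(0)-9\lambda_0^{2-\beta}E_+\ge c_1\F_0-9\lambda_0^{2-\beta}E_+ ,
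\]
where $c_1>0$ depends only on the fixed parameters.

On the other hand, \eqref{eq:sub} and maximality in $t$ give, for $t$ near $0$,
\[
\F_0+J(t)-J(0)\le\F(\widetilde\rho(t))\le\frac{w\F_0}{1-(t_0+\lambda_0^2t)^2},
\]
with equality at $t=0$. Hence $J''(0)\le8\lambda_0^4w^{-2}\F_0$.

It follows that $\F_0\lesssim_*\lambda_0^{2-\beta}E_+$ or $w\lesssim_*\lambda_0^2$. In the first case $\Gamma(t_0,\lambda_0)\lesssim_*E_+$. In the second case, \eqref{eq:F0} gives
\[
\Gamma(t_0,\lambda_0)\lesssim_*\lambda_0^{2-\sigma-3\beta}(1+M)^3\le(1+M)^3 .
\]
This proves \eqref{eq:Gamma}.

\textbf{Step 3. The $H^1$ bound.} Write $\rho=\rho(0)$. By \eqref{eq:Gamma}, we have $\F(\rho_\lambda)\le\kappa$ for all $\lambda\le\lambda_*$, where
\[
\lambda_*=\bigl(c_2(1+M+E_+)^{-3}\bigr)^{1/\sigma}
\]
and $c_2>0$ depends only on the fixed parameters. Testing $\F(\rho_\lambda)$ with the single pair $(x/\lambda,2)$ gives
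\[
\tfrac32\lambda^{-\beta}\rho(B(x,\lambda))-16\kappa\le\kappa .
\]
Thus $Z_\lambda(\R)$ is empty for $\lambda\le\lambda_*$. Lemma \ref{lem:GN}, with $\zeta=1$ and $\Theta=\infty$, yields
\[
\|u(0)\|_{L^{p+1}}^{p+1}\le8\int\rho^{q+1}\le\frac12\|\partial_xu(0)\|_{L^2}^2+CM\lambda_*^{-2}.
\]
Since $\gamma\le0$, we also have $\|\partial_xu(0)\|_{L^2}^2\le2E_++\frac13\|u(0)\|_{L^{p+1}}^{p+1}$. Therefore
\[
\|\partial_xu(0)\|_{L^2}^2\le3E_++CM\lambda_*^{-2}\le C_p(1+M+E_+)^{7/\sigma}.
\]
As $7/\sigma=14/(p-5)$, the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm:dyn}}

(1). Apply Theorem \ref{thm:bound} with $\tau=1$ at each $t\ge1$.

(2). The local theory shows that $T_+$ is lower semicontinuous. Suppose that it is not upper semicontinuous at $u_0$. Then $T=T_+(u_0)$ is finite, and there are $\tau\in(0,T/2)$ and data $u_{0,j}\to u_0$ with $T_+(u_{0,j})\ge T+2\tau$. By Theorem \ref{thm:bound}, the corresponding solutions $u_j$ are bounded in $H^1$ on $(T/2,T)$, uniformly in $j$. Since $u_j(t)\to u(t)$ in $H^1$ for each $t<T$, the solution $u$ is bounded on that interval too. This contradicts $T<\infty$.

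(3). A boundary point is a limit of forward global data. It is forward global by (2) and bounded by (1). It does not scatter, because the set of scattering data is open by the small data theory \cite{BV,II} and continuous dependence.

(4). Take $\tau=(T_+-t)/2$ in Theorem \ref{thm:bound}. As $\tau\to0$, the bound for $\|\partial_xu(t)\|_{L^2}^2$ is $O(\tau^{-a})$ with
\[
a=1-s_c+\frac{14s_c}{p-5}=1-s_c+\frac7{p-1}<\frac{11}4 .
\]
This gives the stated rate. \qed

\appendix

\section{Proof of Lemma \ref{lem:env}}
\label{appA}

We follow \cite{LY} for (1) and for the description of the envelope. Assume $F\not\equiv0$, so that $g_*>0$.

(1). Let $m(x,y)$ be the expression whose supremum is $g_*(x)$. It is an average of $g$ between $x$ and $y$. It tends to $g(x)$ as $y\to x$, and it is at most $2\|g\|_{L^1}/|y-x|$. Hence $g_*\ge g$ and $g_*\to0$ at infinity. The function $\sqrt{g_*}$ is a supremum of $L^2$ norms of translates of $F$ with respect to probability measures. So it inherits any modulus of continuity of $F$, and it converges uniformly when $F$ does. By weak lower semicontinuity, it suffices to prove the derivative bound for $F\in C_c^\infty$.

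Let $\sqrt{g_*}$ be differentiable at $x$. If $g_*(x)=g(x)$, its derivative is $F'(x)$. Otherwise $g_*(x)=m(x,y)$ for some $y$, and
\[
g_*'(x)=\partial_xm(x,y)=\frac2{y-x}\bigl(g_*(x)-g(x)\bigr).
\]
Let $I$ be the interval between $x$ and $y$. Since $\sqrt{g_*(x)}\le\max_IF$,
\[
|(\sqrt{g_*})'(x)|\le\frac2{|I|}\bigl(\sqrt{g_*(x)}-F(x)\bigr)\le\frac2{|I|}\int_I|F'| .
\]
The Hardy--Littlewood maximal theorem gives the bound.

(2). Let $\Psi''=g-\theta$, and let $w_\theta\ge0$ be the difference between the least concave majorant of $\Psi$ and $\Psi$. Then $w_\theta(x)=0$ exactly when the tangent line at $x$ lies above $\Psi$. By Taylor's formula, this means $g_*(x)\le\theta$. The majorant is affine on each component of $\Omega_\theta$, and $w_\theta=w_\theta'=0$ at its endpoints. Thus $g$ has mean $\theta$ on each component, and
\begin{equation}
\label{eq:w}
w_\theta''=(\theta-g)1_{\Omega_\theta}.
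\end{equation}
If $I$ is a component of an open set $\Omega$, then $\int_I\phi_\Omega\Psi''$ is the area between the graph of $\Psi$ and its chord over $I$, counted with sign. It is at most $\int_Iw_\theta$, with equality for the components of $\Omega_\theta$. This proves (2).

(3). The value $w_\theta(x)$ is the supremum, over intervals $[a_1,a_2]\ni x$, of the height of the chord above $\Psi$ at $x$. For a fixed interval, this height is an affine function of $\theta$ with slope $-\frac12(x-a_1)(a_2-x)$. The supremum is attained by the component of $\Omega_\theta$ containing $x$, or by the single point $x$ if $x\notin\Omega_\theta$. So $w_\theta(x)$ is convex in $\theta$, and $\partial_\theta w_\theta(x)=-\phi_{\Omega_\theta}(x)$ for almost every $\theta$. Hence $\phi=\int\mu'(\theta)w_\theta\,d\theta$. By \eqref{eq:w},
\[
\phi''=\int_0^{g_*}\mu'(\theta)(\theta-g)\,d\theta ,
\]
and an integration by parts gives (3). \qed

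\end{document}
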